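\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jl}{\langle\lambda\rangle}

\title[The growth threshold for completeness]{The growth threshold for completeness of eigenfunctions of Schr\"odinger operators with purely imaginary potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask when the generalized eigenfunctions of $P=-\partial_x^2+iV(x)$ on the half-line are complete, for a nondecreasing potential $V$ tending to infinity. The Keldysh--Lidskii theory requires a growth faster than $x^{2/3}$. We show that the threshold is $\sqrt{\log x}$. Above it, completeness holds with no regularity assumption on $V$, for all boundary conditions outside a set of Hausdorff dimension zero. For slowly varying analytic potentials and every boundary condition, completeness holds if and only if $\int^\infty xV'(x)^2dx=\infty$.
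\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Schr\"odinger operators with a purely imaginary potential arise in superconductivity \cite{AH} and in the diffusion of a scalar by a shear flow \cite{CG}. Arnaiz, Bony and Michel \cite{ABM} have shown that the leftmost eigenvalues of $-h^2\Delta+iV$ are governed by model operators such as $-\partial_x^2+i|x|^\alpha$, and have expanded the semigroup along the corresponding eigenmodes. Behind any such expansion lies a question which the selfadjoint theory does not meet: do the generalized eigenfunctions span the space? Compactness of the resolvent is not enough, since $-\partial_x^2+ix$ on $\R$ has no eigenvalue.

For a confining potential $V\ge0$, the general tool is the theorem of Keldysh and Lidskii \cite{Ke,Li}. A vector orthogonal to the generalized eigenfunctions produces an entire function, bounded outside a quadrant, and the Phragm\'en--Lindel\"of principle applies if its order is less than $2$. In dimension one this means $V\ge cx^\alpha$ with $\alpha>2/3$. Almog \cite{AIM} asked what happens below this exponent, already for $V=x^\alpha$. The order is then too large, and it becomes infinite for potentials growing more slowly than all powers. Our aim is to find the growth that completeness really requires.

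\subsection{Framework and main result}
Let $V:[0,\infty[\,\to[0,\infty[$ be nondecreasing and tend to $+\infty$. For $\vartheta\in[0,\pi/2]$, consider on $L^2(\R^+)$ the operator
\begin{equation}
P=P_\vartheta=-\partial_x^2+iV(x),\qquad \cos\vartheta\,u(0)=\sin\vartheta\,u'(0),
\end{equation}
defined by its sectorial form. The values $\vartheta=0$ and $\pi/2$ give the Dirichlet and Neumann conditions. The resolvent is compact and the numerical range lies in $Q=\{\re\lambda\ge0,\ \im\lambda\ge0\}$. We call $P$ \emph{complete} if its generalized eigenfunctions span a dense subspace.

\begin{assumption}[Growth]\label{h1}
There is a positive nonincreasing function $\omega$ on $[0,\infty[$, with $\omega(2b)\ge c\,\omega(b)$ for some $c>0$ and $\int_0^\infty\omega=\infty$, such that
\[
V(2x)-V(x)\ge\omega(V(x))\qquad\text{for $x$ large.}
\]
\end{assumption}

\begin{example}\rm
Assumption \ref{h1} holds as soon as
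\[
\liminf_{x\to\infty}\big(V(2x)^2-V(x)^2\big)>0,
\]
with $\omega(b)=c/(1+b)$. Thus one may take $V=\sqrt{\log(1+x)}+V_1$, where $V_1\ge0$ is an arbitrary nondecreasing function. Jumps and flat parts are also compatible with Assumption \ref{h1}.
\end{example}

For $\lambda\in\C$, the equation
\begin{equation}\label{ode}
-\varphi''+iV\varphi=\lambda\varphi
\end{equation}
has a solution $y\ne0$ with $y',\sqrt V y\in L^2$, unique up to a factor. We call it the Weyl solution and set
\[
w_\vartheta(\lambda)=\frac{|\cos\vartheta\,y(0)-\sin\vartheta\,y'(0)|}{|y(0)|+|y'(0)|},\qquad \jl=2+|\lambda|.
\]
We say that $\vartheta$ is \emph{tempered} if $w_\vartheta^{-s}\jl^{-N}$ is integrable on $\{\re\lambda\ge0\}$ for some $s,N>0$.

\begin{theorem}[Completeness]\label{t1}
Under Assumption \ref{h1}, $P_\vartheta$ is complete for every tempered $\vartheta$. The values of $\vartheta$ which are not tempered form a set of Hausdorff dimension zero.
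\end{theorem}

For pure powers, the Dirichlet and Neumann conditions are tempered. This answers Almog's question.

\begin{corollary}\label{c1}
For all $\alpha>0$, the eigenfunctions of $-\partial_x^2+i|x|^\alpha$ are complete in $L^2(\R)$, and in $L^2(\R^+)$ with the Dirichlet or the Neumann condition.
\end{corollary}

As far as we know, the published results beyond the Keldysh--Lidskii range concern $-\partial_x^2+cx^\alpha$ only. Savchuk and Shkalikov \cite{SS} treated $\alpha=1$ and $|\arg c|<5\pi/6$. Tumanov \cite{T1,T2} proved completeness for $\alpha<2$ and $|\arg c|<\theta_0(\alpha)$, by a WKB analysis near one ray. For $c=i$, this covers $\alpha>\alpha_0$ with some $\alpha_0<2/3$, but no $\alpha\le1/2$, since $\theta_0(\alpha)<\pi\alpha$. Theorem \ref{t1} needs neither homogeneity nor analyticity.

Our proof starts from the same entire function $F$ as these works, but it does not use the order of $F$. It compares $F$ with its Schwarz reflection in a slightly inclined curve. On the left of the curve, $F$ equals a polynomially bounded function which is holomorphic up to an error $e^{-H}$, in the spirit of Dyn'kin's extensions \cite{Dy}. On the right, $|F|$ is at most $e^{H}$ for the same action $H$. Since $H$ decreases from left to right, the two exponentials compensate each other. The condition $\int\omega=\infty$ is what allows the curve to reach the imaginary axis. The averaging over $\vartheta$ is the classical argument by which deficient values of a meromorphic function are shown to be rare \cite{Ne}.

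We do not know whether a monotone potential can have an exceptional boundary condition. Potentials changing sign, for which \cite{ABM} asks whether the spectrum is non-empty, are not considered here.

\subsection{Slowly varying potentials}
The next result shows that the divergence of $\int\omega$ is the right condition. Let $\mathsf D=z\,d/dz$.

\begin{assumption}[Slow variation]\label{h2}
$V$ extends holomorphically to $\Sigma=\{|\arg z|<2\pi/3\}$ and continuously to its vertex. On $]0,\infty[$ we have $V'>0$, and $xV'(x)$ is monotone for $x$ large. As $z\to\infty$ in $\Sigma$,
\[
\mathsf DV/V\to0\qquad\text{and}\qquad \mathsf D^2V/\mathsf DV=O(\mathsf DV/V).
\]
\end{assumption}

\begin{theorem}[Sharp criterion]\label{t2}
Suppose that Assumption \ref{h2} holds and let $\vartheta\in[0,\pi/2]$ be arbitrary. Then $P_\vartheta$ is complete if and only if
\begin{equation}\label{crit}
\int_1^\infty xV'(x)^2\,dx=\infty .
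\end{equation}
When \eqref{crit} fails, the closed span of the generalized eigenfunctions has infinite codimension.
\end{theorem}

\begin{example}\rm
The potentials $V=\log^\beta(1+x)$, $\beta>0$, satisfy Assumption \ref{h2}. Whatever the boundary condition,
\[
-\partial_x^2+i\log^\beta(1+x)\ \text{ is complete}\quad\Longleftrightarrow\quad\beta\ge1/2 .
\]
Splitting into even and odd functions gives the same statement for $\log^\beta(1+|x|)$ on $\R$.
\end{example}

\subsection{Application to time evolution}
The semigroup $e^{-tP}$ is a contraction. Hence, when $P$ is complete, every solution of $\partial_tu+Pu=0$ is a limit, uniformly in $t\ge0$, of finite sums of eigenmodes $e^{-\lambda t}t^sf_{\lambda,s}$. When \eqref{crit} fails in Theorem \ref{t2}, there is instead an infinite-dimensional space of solutions whose coefficients on all the eigenmodes vanish.

\section{Completeness of the eigenfunctions}

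\subsection{Construction of an entire function}
The adjoint of $P$ is its complex conjugate, so the Riesz projections of $P$ are symmetric for the bilinear form $\int fg$. Thus $\bar f$ is orthogonal to all the generalized eigenfunctions if and only if
\[
u(\lambda)=(P-\lambda)^{-1}f
\]
extends to an entire function. We then call $f$ \emph{invisible}. The space of invisible vectors is invariant under $(P+1)^{-1}$, which has no eigenvector in it. It is therefore trivial or infinite-dimensional.

Let $f$ be invisible, with $\|f\|\le1$. Let $\phi$ solve \eqref{ode} with $(\phi,\phi')(0)=(\sin\vartheta,\cos\vartheta)$, and define the entire function $F$ by
\[
(u,u')(0,\lambda)=F(\lambda)(\sin\vartheta,\cos\vartheta).
\]
Green's formula with the Weyl solution gives
\begin{equation}\label{green}
F(\lambda)\big(\cos\vartheta\,y(0)-\sin\vartheta\,y'(0)\big)=\int_0^\infty fy\,dx .
\end{equation}
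Write $[\varphi](x)=|\varphi(x)|+|\varphi'(x)|$. On an interval of length $1$ where $V\le C\jl$, the equation for $u$ yields
\begin{equation}\label{sob}
[u](x)\le C(\jl\|u\|+1).
\end{equation}
In particular,
\begin{equation}\label{out}
|F(\lambda)|\le C\jl\big(1+\operatorname{dist}(\lambda,Q)^{-1}\big).
\end{equation}

We always write $\lambda=a+ib$, and square roots are principal. Let $X=X(b)$ be the length of the interval $\{V<b\}$, and set
\[
S(x,\lambda)=\int_0^x\im\sqrt{\lambda-iV}\quad(a\ge0),\qquad H(\lambda)=\int_0^\infty j\big(a_+,(b-V)_+\big)\,dx,
\]
where $j(a,s)=\im\sqrt{a+is}$. For $a\ge0$, $S$ is nondecreasing on $[0,X]$, nonincreasing afterwards, and $S(X,\lambda)=H(\lambda)$. For $a,s\ge0$,
\begin{equation}\label{j}
j\asymp s(a+s)^{-1/2},\qquad -\partial_aj\asymp s(a+s)^{-3/2}.
\end{equation}
In this section, $g_1\lesssim g_2$ means $g_1\le C(\jl+X(b))^Cg_2$. The main step is the following uniqueness result, proved in Section \ref{sp}.

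\begin{proposition}\label{main}
Suppose that Assumption \ref{h1} holds. If $f$ is invisible and $|F|\lesssim e^{H}$ on $\C$, then $f=0$.
\end{proposition}

\subsection{Growth of the solutions}
The first lemma only uses the monotonicity of $V$.

\begin{lemma}\label{wkb}
Let $a\ge0$, $0\le x_1<x_2$ and $L=\jl+x_2+\sup_{]x_1,x_2[}V$. Let $\varphi\ne0$ solve \eqref{ode} and put $G=\log([\varphi](x_2)/[\varphi](x_1))$. Then
\[
|G|\le\int_{x_1}^{x_2}\big|\im\sqrt{\lambda-iV}\big|+C\log L .
\]
If $\pm\im(\varphi'\bar\varphi)\le0$ on $[x_1,x_2]$, then $G=\pm\big(S(x_2,\lambda)-S(x_1,\lambda)\big)+O(\log L)$.
\end{lemma}

\begin{proof}
Choose a smooth nondecreasing $V_0$ with $0\le V_0\le L$ and $\int_{x_1}^{x_2}|V-V_0|\le L^{-2}$. Put $k=\sqrt{\lambda+L^{-2}-iV_0}$. Then $L^{-1}\le|k|\le2L$, $\re k\ge|k|/\sqrt2$, and $\varphi''=(\rho-k^2)\varphi$ with $\int|\rho/k|\le2$. It follows that $\int|k-\sqrt{\lambda-iV}|\le2$. Since $V_0$ is monotone, $\int|k'/k|\le C\log L$. The functions $\xi_\pm=\varphi'\pm ik\varphi$ satisfy
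\[
\xi_\pm'=\pm ik\,\xi_\pm+(\rho\pm ik')\varphi,\qquad |\xi_+|+|\xi_-|\asymp|\varphi'|+|k\varphi| .
\]
Gronwall's lemma gives the first estimate. If $\pm\im(\varphi'\bar\varphi)\le0$, then $|\xi_\mp|\ge|\varphi|\re k$, so $|\xi_\mp|\asymp|\varphi'|+|k\varphi|$. Hence $(\log|\xi_\mp|)'=\pm\im k+O((|\rho|+|k'|)/|k|)$, and we integrate.
\end{proof}

The sign condition will come from the identities
\begin{equation}\label{flux}
\im(\phi'\bar\phi)(x)=-\int_0^x(b-V)|\phi|^2,\qquad \im(y'\bar y)(x)=-\int_x^\infty(V-b)|y|^2 .
\end{equation}

Suppose now that Assumption \ref{h1} holds. Replace $\omega(b)$ by $\min(\omega(b_++1),(1+b_+)^{-1})$, defined for all $b\in\R$. This function is still nonincreasing and doubling. Its integral still diverges: either the minimum is eventually the first term, or the integral over $[b/2,b]$ is at least $1/3$ for arbitrarily large $b$. Applying Assumption \ref{h1} at a point beyond $X(b)$, we get
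\begin{equation}\label{om}
c(1+b_+)^{-C}\le\omega(b)\le(1+b_+)^{-1},\qquad X(b+\omega(b))\le2X(b)+C .
\end{equation}
Thus $\omega$ and $1+X$ change by bounded factors when $b$ moves by $O(\omega(b))$. Moreover, for some $b_0$,
\begin{equation}\label{third}
\omega(b)\le b-V(x)\le b\qquad\text{if } b\ge b_0,\ x\le X(b)/3 .
\end{equation}
By \eqref{j}, this implies
\begin{equation}\label{H1}
H(\lambda)\ge cX\omega\,(a_++\omega)^{-1/2}\qquad(b\ge b_0).
\end{equation}
In the right half-plane, $|\sqrt z-\sqrt{z'}|\le|z-z'|\max(|z|,|z'|)^{-1/2}$. Therefore
\begin{equation}\label{H2}
|H(\lambda')-H(\lambda)|\le C(1+X)\,\frac{|\lambda'-\lambda|}{(a_++|\lambda'-\lambda|)^{1/2}}\qquad\text{if }|\lambda'-\lambda|=O(\omega(b)).
\end{equation}

\begin{lemma}\label{apriori}
If $a\le0$, then $\|u\|+|F|\lesssim1$. If $a\ge0$, then $w_\vartheta|F|\lesssim e^H$.
\end{lemma}

\begin{proof}
Let $X_+=X(b+\omega(b))$, so that $V-b\ge\omega$ beyond $X_+$. If $a\le0$, the real part of $\langle(P-\lambda)u,u\rangle$ gives $\|u'\|^2\le\|u\|$. Let $\chi$ increase linearly from $0$ to $1$ on $[X_+,X_++1]$ and be constant on each side. The imaginary part of $\langle(P-\lambda)u,\chi u\rangle$ gives $\omega\int\chi|u|^2\le\|u\|+\|u'\|\|u\|$. With Poincar\'e's inequality on $[0,X_++2]$, we obtain $\|u\|^2\lesssim\|u\|+\|u\|^{3/2}$. So $\|u\|\lesssim1$, and \eqref{sob} bounds $F$.

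If $a\ge0$, normalize $[y](0)=1$. The first part of Lemma \ref{wkb} gives $[y]\lesssim e^H$ on $[0,X]$. By \eqref{flux}, the second part extends this bound to $[X,X_+]$. Finally $\omega\int_{X_+}^\infty|y|^2\le[y](X_+)^2$ by \eqref{flux}. Hence $\|y\|\lesssim e^H$, and we use \eqref{green}.
\end{proof}

\subsection{Completeness for tempered boundary conditions}
\begin{proof}[Proof of Theorem \ref{t1}]
Let $\vartheta$ be tempered and $f$ invisible. On the disc of center $\lambda$ and radius $\min(\omega(b),(1+X)^{-2})$, the function $H$ varies by $O(1)$, by \eqref{H2}. The mean value inequality for $|F|^s$ on this disc and Lemma \ref{apriori} give $|F(\lambda)|\lesssim e^{H(\lambda)}$. Proposition \ref{main} shows that $f=0$.

Suppose that the Borel set of non-tempered $\vartheta$ has positive dimension. By Frostman's lemma \cite[Theorem 8.8]{Ma}, it carries a probability measure $\nu$ with $\nu(J)\le C|J|^{2s}$ for all intervals $J$ and some $s>0$. Taking the real or imaginary part of $(y(0),y'(0))$, we see that $w_\vartheta(\lambda)\ge c|\sin(\vartheta-\vartheta_0)|$ for some real $\vartheta_0=\vartheta_0(\lambda)$. Hence $\int w_\vartheta^{-s}d\nu(\vartheta)$ is bounded uniformly in $\lambda$. By Fubini's theorem, $w_\vartheta^{-s}\jl^{-3}$ is integrable for $\nu$-almost every $\vartheta$, a contradiction.
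\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Assumption \ref{h1} holds with $\omega$ constant. The decaying solution $y_0(x,z)$ of $-y_0''+x^\alpha y_0=zy_0$ also decays in the sector $|\arg x|<\pi/(\alpha+2)$, by the Liouville--Green approximation \cite[Chapter 6]{Ol}. Thus $y(x,\lambda)=y_0(\kappa x,\kappa^{-2}\lambda)$ with $\kappa=e^{i\pi/(2\alpha+4)}$, and
\[
y'(0)/y(0)=\kappa\,m(\kappa^{-2}\lambda),
\]
where $m$ is the Weyl function of $-\partial_x^2+x^\alpha$. As $m$ and $-1/m$ are Herglotz functions, $|m(z)|^{\pm1}\le C\langle z\rangle^2/|\im z|$. So $\vartheta=0$ and $\pi/2$ are tempered, with $s=1/2$. The zeros and poles of $m$ are simple, so there is no Jordan block. The case of $\R$ follows by parity.
\end{proof}

\subsection{Proof of Proposition \ref{main}}\label{sp}

\subsubsection{An almost holomorphic approximation}
Let $g=\phi'-i\phi$. If $b\ge V(x)$, \eqref{flux} gives $|g(x)|^2\ge|\phi(x)|^2+|\phi'(x)|^2$. So
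\[
D(x,\lambda)=\frac{u'-iu}{g},\qquad J(x,\lambda)=-\partial_xD=\frac fg-\frac{iV-\lambda+1}{g^2}\int_0^xf\phi
\]
are holomorphic in $\lambda$ near $\{b\ge V(x)\}$. Here we used $u\phi'-u'\phi=\int_0^xf\phi$. Since $D(0,\lambda)=F(\lambda)$, we have
\[
F(\lambda)-\widetilde F(\lambda)=D(X(b),\lambda),\qquad\text{where}\quad\widetilde F(\lambda)=\int_0^{X(b)}J(x,\lambda)\,dx .
\]
For $a\ge0$ and $b\ge V(x)$, Lemma \ref{wkb} gives $\log[\phi](x)=S(x,\lambda)+O(\log(\jl+x))$. Hence
\[
|J(x,\lambda)|\le C(\jl+x)^C(1+|f(x)|)\,e^{-S(x,\lambda)}.
\]
We draw three consequences, valid for $a\ge0$:
\begin{align}
|\widetilde F(\lambda)|&\le C\jl^C,\label{e1}\\
|J(x,\lambda)|&\lesssim(1+|f(x)|)\,e^{-H(\lambda)}\qquad\text{if } b=V(x),\label{e2}\\
|F(\lambda)-\widetilde F(\lambda)|&\lesssim e^{-H(\lambda)}\qquad\text{if } a=0.\label{e3}
\end{align}
For \eqref{e1}, note that \eqref{third} gives $S(x,\lambda)\ge cx\,\omega(b)\jl^{-1/2}$ on $[0,X]$ when $b\ge b_0$, while $X$ is bounded when $b\le b_0$. For \eqref{e2}, $b=V(x)$ implies $S(x,\lambda)=H(\lambda)$ and $x\le2X+C$. For \eqref{e3}, we have $[u](X)\lesssim1$ by Lemma \ref{apriori} and \eqref{sob}, and $|g(X)|^{-1}\lesssim e^{-H}$.

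\subsubsection{Construction of a reflection}
Choose an integer $q$ such that $\omega(b')\le C(b/b')^q\omega(b)$ for $1\le b'\le b$, and set
\[
\widetilde\omega(\zeta)=\sum_{n\ge0}\omega(2^n)\,\frac{2^{-n}\zeta}{(1+2^{-n}\zeta)^{q+2}} .
\]
This function is holomorphic for $\re\zeta>0$. Splitting the sum at $2^n=|\zeta|$ shows that $|\widetilde\omega(\zeta)|\le C\omega(\re\zeta)$ for $\re\zeta\ge1$. Also $\widetilde\omega(t)\ge c\,\omega(t)$ for real $t\ge1$.

Let $A\ge1$, and let $\eta>0$ be small. For $\zeta=t+i\tau$ with $t\ge-2$, define
\[
\Theta(\zeta)=\frac\eta A\int_0^\zeta\widetilde\omega(s+3)\,ds,\qquad \Lambda(\zeta)=A+i\zeta-\Theta(\zeta).
\]
Then $|\Theta'|\le C\eta\,\omega(t)/A\le1/4$, so $\Lambda$ is injective and bi-Lipschitz. Since $\int\omega=\infty$, there is a unique $T>0$ with $\Theta(T)=A$. \emph{This is the only use of the divergence of $\int\omega$.} The set
\[
\Omega=\{t\ge-1,\ \tau\ge0,\ \re\Lambda(\zeta)\ge0\}
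\]
is compact and contained in $\{t\le T,\ \tau\le2A\}$. Its image $\Lambda(\Omega)$ is a curvilinear triangle. Its sides are the curve
\[
\Gamma_A=\{A-\Theta(t)+it;\ -1\le t\le T\},
\]
a segment of the imaginary axis, and the bottom side, image of $\{t=-1\}$.

The mirror image of $\lambda=\Lambda(\zeta)$, $\zeta\in\Omega$, is $\lambda^*=a^*+ib^*=\Lambda(\bar\zeta)$. For $\eta$ small,
\begin{equation}\label{mir}
a^*=a+2\tau\le6A,\qquad |b-t|=|b^*-t|\le C\eta\,\omega(t)\tau/A\le\omega(t)/4 .
\end{equation}
For an integer $N$ to be chosen, put
\[
I^2=\int_{-1}^T|F(\Lambda(t))|^2(t+3)^{-2N}dt .
\]
From now on, constants are independent of $A$, and exponents are independent of $N$.

\begin{lemma}\label{key}
If $\eta$ is small enough, then for all $\lambda=\Lambda(t+i\tau)\in\Lambda(\Omega)$,
\[
e^{-H(\lambda)}|F(\lambda^*)|\lesssim\exp\big(-cX\omega^2A^{-3/2}\big)\,A^C\big(1+(t+4)^NI\big).
\]
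\end{lemma}

\begin{proof}
If $b\le b_0$, then $X$ and $H$ are bounded at $\lambda$ and $\lambda^*$, and the hypothesis $|F|\lesssim e^H$ suffices. Let $b\ge b_0$. We may increase $b_0$ so that $X\ge1$. Write $\omega=\omega(t)\asymp\omega(b)$, and let $\eta_1>0$ be small.

\underline{Case 1}: $\tau\le\eta_1\omega$. On the disc $|\zeta'-t|\le\omega$, \eqref{H1} and \eqref{H2} give $|F\circ\Lambda|\lesssim e^{CH(\lambda)}$. Take $\zeta'$ non-real with $|\zeta'-t|\le2\eta_1\omega$, and consider the half-disc containing it. Seen from $\zeta'$, the half-circle has harmonic measure at most $C\eta_1$. On the diameter, the density of the harmonic measure is bounded by the Poisson kernel of the half-plane, whose $L^2$ norm is $O(|\im\zeta'|^{-1/2})$. Subharmonicity of $\log|F\circ\Lambda|$ and Jensen's inequality give
\[
|F(\Lambda(\zeta'))|\lesssim e^{C\eta_1H(\lambda)}\big(1+|\im\zeta'|^{-1/2}\|F\circ\Lambda\|_{L^2(t-\omega,t+\omega)}\big).
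\]
Beyond $T$ we have $\re\Lambda<0$, so Lemma \ref{apriori} shows that the last norm is $\lesssim1+(t+4)^NI$. Fix $\eta_1$, independently of $\eta$, so that $C\eta_1\le1/2$. Averaging over the disc of center $\bar\zeta$ and radius $\eta_1\omega$, we obtain
\[
|F(\lambda^*)|\lesssim e^{H(\lambda)/2}\big(1+(t+4)^NI\big).
\]
We conclude with \eqref{H1}.

\underline{Case 2}: $\tau\ge\eta_1\omega$, so that $\eta_1\omega\le a^*\le6A$. We claim that
\[
s(a^*+s)^{-3/2}\ge c\,\frac{\omega}{A\sqrt{a^*}}\qquad\text{for }\omega(b)\le s\le b .
\]
This is clear if $s\le a^*$. If $s\ge a^*$, the left side is at least $cb^{-1/2}\ge c\sqrt\omega$ by \eqref{om}, and $\sqrt\omega\ge\sqrt{\eta_1}\,\omega/\sqrt{a^*}$. The claim, \eqref{j} and \eqref{third} give the first inequality below, and \eqref{H2} and \eqref{mir} give the second:
\[
H(\lambda)-H(a^*+ib)\ge c\,\frac{X\omega\tau}{A\sqrt{a^*}},\qquad |H(\lambda^*)-H(a^*+ib)|\le C\eta\,\frac{X\omega\tau}{A\sqrt{a^*}} .
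\]
The constants $c,C$ do not depend on $\eta$. For $\eta$ small, it follows that $H(\lambda)-H(\lambda^*)\ge cX\omega^2A^{-3/2}$. We conclude with the hypothesis on $F$ at $\lambda^*$.
\end{proof}

\subsubsection{The estimate on the curve}
The function
\[
E(\lambda)=\overline{F(\lambda^*)}\,(\zeta+3)^{-2N}\Lambda'(\zeta)^{-1},\qquad\zeta=\Lambda^{-1}(\lambda),
\]
is holomorphic near $\Lambda(\Omega)$, and $\int_{\Gamma_A}FE\,d\lambda=I^2$. Apply Cauchy's theorem to $FE$ on $\Lambda(\Omega)$, and to $J(x,\cdot)E$ on $\Lambda(\Omega)\cap\{b\ge V(x)\}$. Integrate the second identity in $x$ and subtract it from the first. With $\ell_x=\Lambda(\Omega)\cap\{b=V(x)\}$ oriented to the right, we get
\[
\oint_{\partial\Lambda(\Omega)}(F-\widetilde F)E\,d\lambda=\int_0^\infty\!\!\int_{\ell_x}J(x,\lambda)E(\lambda)\,d\lambda\,dx .
\]
Fubini's theorem applies because $\ell_x$ is empty for $x$ large.

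We bound each term other than $I^2$, for $N$ large. On $\Gamma_A$, \eqref{e1} and the Cauchy--Schwarz inequality give $\int|\widetilde FE|\le CA^CI$. On the bottom side, $\widetilde F=0$ and $b,b^*\le-3/4$, so \eqref{out} bounds the contribution by $CA^C$. For the two remaining terms, note that $1/\omega\le C(t+3)^C$. Hence the exponential in Lemma \ref{key} absorbs any power of $X$, at the cost of a power of $A(t+3)$. With \eqref{e3} and \eqref{e2}, we find
\begin{align*}
|(F-\widetilde F)E|&\le CA^C(t+3)^{-2}(1+I)&&\text{on the imaginary axis},\\
|J(x,\cdot)E|&\le CA^C(1+|f(x)|)(1+x)^{-2}(1+I)&&\text{on }\ell_x .
\end{align*}
Since $\ell_x$ has length at most $A$, we obtain $I^2\le CA^C(1+I)$. Therefore
\begin{equation}\label{I}
I\le CA^C .
\end{equation}

Every large $\lambda\in Q$ lies on exactly one curve $\Gamma_A$, with $1\le A\le C\jl$. Along these curves, $\partial a/\partial A=1+\Theta(b)/A\le2$. Integrating \eqref{I} in $A$ shows that $|F|^2\jl^{-N'}$ is integrable on $Q$ for some $N'$. By \eqref{out}, $|F|^{1/2}\jl^{-N''}$ is then integrable on $\C$ for some $N''$. The mean value inequality implies that $F$ is a polynomial.

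The Cauchy data of $u$ at $0$ are thus polynomials in $\lambda$. By Gronwall's lemma, $\lambda\mapsto u(\lambda)|_{[0,x]}$ is entire of order at most $1$ with values in $L^2(0,x)$, for each $x$. It is bounded outside the quadrant $Q-1-i$ and tends to $0$ as $\lambda\to-\infty$. The Phragm\'en--Lindel\"of principle and Liouville's theorem give $u=0$. So $f=0$, and Proposition \ref{main} is proved.

\section{The case of slowly varying potential}

In this section Assumption \ref{h2} holds. Put $\delta_r=rV'(r)$ and $\delta=\delta(b)=\delta_{X(b)}$. The functions $V(r)$ and $\delta_r$ are slowly varying, so they and their inverses are $O(r^\varepsilon)$ for all $\varepsilon>0$. We use Potter's bounds and Karamata's theorem \cite[Section 1.5]{BGT} for such functions. Locally uniformly for $t\in\R$ and $|s|<2\pi/3$,
\begin{equation}\label{slow}
V(re^{t+is})=V(r)+\delta_r\,(t+is+o(1))\qquad(r\to\infty).
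\end{equation}
With primes denoting derivatives in $b$, Assumption \ref{h2} and Cauchy's inequality give
\begin{equation}\label{del}
X'=X/\delta,\qquad|\delta'|+|\delta\delta''|\le C\delta/b=o(1).
\end{equation}
Condition \eqref{crit} reads $\int^\infty\delta(b)\,db=\infty$.

\subsection{Solutions in the complex domain}
\begin{lemma}\label{ric}
Let $s_0>\pi/2$. There are $R,a_1,b_1$ such that, for $\lambda$ in
\[
\mathcal R=\{b\ge b_1,\ a\ge s_0\delta(b)\}\cup\{-1\le b\le b_1,\ a\ge a_1\},
\]
we have $w_\vartheta(\lambda)\ge c|\lambda|^{-1/2}$. Moreover, \eqref{ode} has solutions $y_\pm$, holomorphic in $\lambda\in\mathcal R$, with $y_\pm(R)=1$, $|y_+'(R)-y_-'(R)|\ge1$ and
\begin{equation}\label{ypm}
\log[y_\pm](x)=\pm S(x,\lambda)+O(|\lambda|^{1/2}+\log x)\qquad(x\ge R).
\end{equation}
\end{lemma}

\begin{proof}
Let $U_\pm=\{|z|\ge R,\ 0\le\mp\arg z\le\pi/2\}$, $k^2=\lambda-iV(z)$ and $r=|z|$. Given $\varepsilon>0$, we can choose $R,b_1,a_1$ so that, on $U_+\cup U_-$,
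\begin{gather*}
\delta_r\le a/s_0+\varepsilon|b-V(r)|,\\
|\re k^2-a|\le(\pi/2+\varepsilon)\delta_r,\qquad|\im k^2-(b-V(r))|\le\varepsilon\delta_r .
\end{gather*}
This follows from \eqref{slow} and \eqref{del}. For $\varepsilon$ small, we deduce
\[
\re k^2+\tfrac12|\im k^2|\ge c(a+|b-V(r)|)\ge c'\delta_r .
\]
So the principal root satisfies $\re k\ge c|k|\ge c'\sqrt{\delta_r}$. Consequently, for $R$ large,
\[
|\partial_zk|/(|k|\re k)\le C/(r\sqrt{\delta_r})\le1/5 .
\]

If $y_\pm'/y_\pm=\mp ik(1-\rho)/(1+\rho)$, equation \eqref{ode} becomes $\rho'=\pm2ik\rho+(1-\rho^2)k'/2k$. We solve it on $U_\pm$ by integrating along vertical half-lines:
\[
\rho(z)=\int_{z\mp i\infty}^z\exp\Big(\pm2i\int_\zeta^zk\Big)\frac{k'}{2k}(1-\rho^2)\,d\zeta .
\]
The exponential has modulus $\exp(-2\int\re k\,|dz|)$. So the right side is a contraction on the unit ball of bounded holomorphic functions, and its fixed point satisfies $|\rho|\le1/10$. This defines $y_\pm$, which extend to $\Sigma$. On $[R,\infty[$ we have $|\arg k|\le\pi/4$, hence $\pm\im(y_\pm'\bar y_\pm)\le0$. Lemma \ref{wkb} gives \eqref{ypm}. In particular $y_+$ is the Weyl solution. The bound on $y_+'(R)-y_-'(R)$ holds because $|k(R)|$ is large.

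Now put $\kappa=\sqrt\lambda$ and $Y(r)=y_+(-ir)$, and write $Y'/Y=-\kappa(1-\widetilde\rho)/(1+\widetilde\rho)$. For $|\lambda|$ large, $|\widetilde\rho(R)|\le1/5$. On $[0,R]$,
\[
\widetilde\rho\,'=2\kappa\widetilde\rho-iV(-ir)(1+\widetilde\rho)^2/2\kappa .
\]
As $\re\kappa\ge|\kappa|/\sqrt2$ is large, the disc $|\widetilde\rho|\le1/5$ is invariant when $r$ decreases. Thus $|y_+'(0)/y_+(0)|\asymp|\lambda|^{1/2}$, which gives the bound on $w_\vartheta$.
\end{proof}

\subsection{Completeness}
Suppose that \eqref{crit} holds. Then so does Assumption \ref{h1}: take $\omega$ constant if $\delta$ is eventually nondecreasing, and $\omega=\delta/2$ for large $b$ otherwise. The doubling property follows from \eqref{del}. Let $f$ be invisible. By Lemmas \ref{apriori} and \ref{ric} and by \eqref{out}, the bound $|F|\lesssim e^H$ holds everywhere except possibly in
\begin{equation}\label{strip}
\{b\ge b_1,\ 0\le a\le s_0\delta(b)\},
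\end{equation}
where $s_0>\pi/2$ is arbitrary. By Proposition \ref{main}, it is enough to prove it in this strip.

We first establish the rough bound
\begin{equation}\label{rough}
\log|F|\le X^{1+o(1)}\qquad(0\le a\le2\delta,\ b\to\infty).
\end{equation}
Let $B$ be the disc of center $\lambda_0=ib-\delta$ and radius $8\delta$, and let $x_1=X(b+9\delta)\le CX$. For $\lambda\in B$, the Dirichlet problem on $[x_1,\infty[$ has resolvent bounded by $1/\delta$. So the Weyl solution with $y(x_1)=1$ is holomorphic on $B$, and $|y'(x_1)|+\|y\|_{L^2(x_1,\infty)}\le X^{o(1)}$. Put $W=\cos\vartheta\,y(0)-\sin\vartheta\,y'(0)$. Gronwall's lemma on $[0,x_1]$ gives $\|y\|+|W|\le e^{K}$ on $B$, with $K=X^{1+o(1)}$.

For a suitable fixed function $\chi$ with compact support, $y-W\chi$ lies in the domain of $P$. Since $\|(P-\lambda_0)^{-1}\|\le1/\delta$, we get at $\lambda_0$
\[
1=|y(x_1)|\le X^{o(1)}\|y\|\le X^{o(1)}|W|.
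\]
By \eqref{green}, $\log|F|\le K-\log|W|$ on $B$. The right side is nonnegative, and its mean on $\partial B$ is at most $K-\log|W(\lambda_0)|$. The Poisson inequality on the disc of half the radius gives \eqref{rough}.

Now use the coordinate $\lambda=iV(z)$, $z=re^{-is}$. By \eqref{slow}, $a=\delta_r(s+o(1))$ and $b=V(r)+o(\delta_r)$. Dominated convergence gives, uniformly for $0\le s\le2$,
\[
H(\lambda)=r\sqrt{\delta_r}\,\big(\mathsf h(s)+o(1)\big),\qquad\mathsf h(s)=\int_0^1j(s,-\log x)\,dx .
\]
We have $\mathsf h>0$ and $\mathsf h'<0$. Hence $\mathsf h(s)/\sin s$ is strictly decreasing on $]0,s_1]$ for some $s_1\in\,]\pi/2,2[$. Fix $\pi/2<s_0<s_0'<s_1$.

The function $Z(z)=z\sqrt{\mathsf DV(z)}=r\sqrt{\delta_r}\,e^{-is}(1+o(1))$ is holomorphic for $r$ large. Given $\varepsilon>0$, define $\gamma$ by $\gamma\sin s_1+\varepsilon\cos s_1=\mathsf h(s_1)+\varepsilon$, and consider
\[
F(iV(z))\exp\big(-(\varepsilon+i\gamma)Z(z)\big)\qquad\text{on }\{r\ge r_0,\ 0\le s\le s_1\}.
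\]
This function is bounded on $s=0$ by Lemma \ref{apriori}. It is bounded on $s=s_1$, since that ray is mapped into $\mathcal R$. By \eqref{rough}, its order is at most $1<\pi/s_1$. The Phragm\'en--Lindel\"of principle gives
\[
\log|F|\le r\sqrt{\delta_r}\,\big(\gamma\sin s+\varepsilon\cos s+o(1)\big).
\]
As $\varepsilon\to0$, $\gamma\to\mathsf h(s_1)/\sin s_1$. So for $\varepsilon$ small, $\gamma\sin s+\varepsilon\cos s<\mathsf h(s)$ on $[0,s_0']$. By \eqref{slow}, the image of $\{0\le s\le s_0'\}$ contains the strip \eqref{strip} for $b$ large. Thus $|F|\le Ce^H$ in that strip, and $P_\vartheta$ is complete.

\subsection{Incompleteness}
Suppose that \eqref{crit} fails. Then $\delta\to0$ and $d(b)=\int_b^\infty\delta$ is finite. We construct an invisible vector $f\ne0$. Throughout, $b$ is large and $2\le a\le4$, so Lemma \ref{ric} applies.

\subsubsection{A subharmonic weight}
Let $K=X\delta/(2\sqrt a)$. We first check that
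\begin{equation}\label{HK}
H=K(1+o(\delta)).
\end{equation}
Indeed $j(a,s)=s/(2\sqrt a)+O(s^3)$, and $\int_0^X(b-V)^3=O(X\delta^3)$ by Potter's bounds. The function $G(b)=\int_0^X(b-V)$ satisfies $G'=X$, while $(X\delta)'=X(1+\delta')$. So \eqref{del} and Karamata's theorem give $G=X\delta(1+O(\delta/b))$, and \eqref{HK} follows.

On the half-strip $\mathcal O=\{b>b_1,\ |a-3|<1-d(b)\}$, with $b_1$ large, set
\begin{gather*}
\sigma=\min\Big(\pi,\frac{1-d(b)-|a-3|}{\delta}\Big),\qquad M=K\beta,\qquad\beta=-\cos\sigma+\delta\beta_1(\sigma),\\
\beta_1(\sigma)=\tfrac12(\sigma\cos\sigma-\sin\sigma-\cos\sigma)+\tfrac14 .
\end{gather*}
One has $\beta_1''+\beta_1=\frac14-\sin\sigma$, $\beta_1(0)=-\frac14$ and $\beta_1(\pi)<-\frac12$. Moreover $\beta_\sigma=(1+\frac\delta2(1-\sigma))\sin\sigma$ is nonnegative and vanishes at $\sigma=\pi$. Thus $M$ is $C^1$ and piecewise smooth.

Where $\sigma<\pi$, \eqref{del} gives
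\begin{gather*}
\delta\sigma_a=\pm1,\qquad\delta\sigma_b=\delta+o(\delta),\qquad\delta^2\Delta\sigma=o(\delta),\\
\delta K_a/K=-\delta/2a,\qquad\delta K_b/K=1+o(\delta),\qquad\delta^2\Delta K/K=1+o(\delta).
\end{gather*}
The derivatives of the coefficient $\delta$ in $\beta$ contribute $o(\delta)$ to the next formula. Therefore
\[
\delta^2\Delta M/K=\beta_{\sigma\sigma}+\beta+(2\mp a^{-1})\,\delta\beta_\sigma+o(\delta)\ge\beta_{\sigma\sigma}+\beta+\delta\beta_\sigma+o(\delta)=\delta/4+o(\delta).
\]
Where $\sigma=\pi$, we have $\delta^2\Delta M/K=1+o(1)$. Hence $M$ is subharmonic on $\mathcal O$.

For any continuous subharmonic function $M$ on a domain of $\C$, H\"ormander's theorem \cite[Theorem 4.4.4]{Ho} provides a holomorphic $\Xi\not\equiv0$ such that $|\Xi|^2e^{-2M}(1+|\lambda|^2)^{-3}$ is integrable. Let $\mathcal O'=\{b\ge b_2,\ \sigma\ge\delta\}\subset\mathcal O$, with $b_2$ large. Since $|\nabla M|\le CX$, the mean value inequality on discs of radius $1/X$ gives $|\Xi|\le X^2e^M$ on $\mathcal O'$. Now $\beta\le1-\delta/2$ everywhere, $\beta\le-1-\delta/5$ where $\sigma=\delta$, and $K\delta=X^{1-o(1)}$. With \eqref{HK}, we obtain on $\mathcal O'$
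\begin{equation}\label{Xi}
\log|\Xi|\le\begin{cases}H-X^{3/4}&\text{everywhere},\\ 0&\text{where }\sigma\le1,\\ -H-X^{3/4}&\text{on the lateral sides }\sigma=\delta .\end{cases}
\end{equation}

\subsubsection{An invisible vector}
For $v\ge b_2$, let $\gamma_v$ be the oriented boundary of $\mathcal O'\cap\{b>v\}$. For $\im\mu<v$, define
\[
f(x)=\int_{\gamma_v}\Xi(\lambda)\phi(x,\lambda)\,d\lambda,\qquad u(x,\mu)=\int_{\gamma_v}\frac{\Xi(\lambda)\phi(x,\lambda)}{\lambda-\mu}\,d\lambda .
\]
For bounded $x$ we have $[\phi](x)\le e^{C|\lambda|}=\exp(X^{o(1)})$, so the integrals converge by \eqref{Xi}. By Cauchy's theorem they do not depend on $v$. Thus $u(x,\cdot)$ is entire. It satisfies the boundary condition and $-u''+(iV-\mu)u=f$.

We show that $f$ and $u$ decay faster than any power of $x$, locally uniformly in $\mu$. Write $\phi=c_+y_++c_-y_-$, where the $c_\pm$ are holomorphic and $|c_\pm|\le e^{C|\lambda|}$ by Lemma \ref{ric}. We treat the two terms separately, using \eqref{ypm}.

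For $y_+$, keep the contour fixed. By \eqref{Xi}, on the whole contour,
\[
|\Xi c_+y_+|\le Cx^C\exp\big(-\tfrac12X^{3/4}-(H-S(x,\lambda))\big).
\]
Here $H-S\ge0$. If $x\le2X$, we use the term $X^{3/4}$. If $x>2X$, then $V-b\ge x^{-o(1)}$ on $[3x/4,x]$, so $H-S\ge x^{1-o(1)}$. In both cases the integrand is $O(e^{-\sqrt x}e^{-\sqrt X})$.

For $y_-$, use the contour $\gamma_{V(x)}$. On its horizontal part, $X=x$ and $S(x,\lambda)=H$, so the first line of \eqref{Xi} applies. On its lateral sides, $X\ge x$ and $S(x,\lambda)\ge0$, so the third line applies. In both cases $|\Xi c_-y_-|\le C\exp(-\frac12X^{3/4})$ with $X\ge x$.

This proves the decay. It follows that $u(\cdot,\mu)$ lies in the domain of $P$ and that $\mu\mapsto u(\cdot,\mu)$ is entire with values in $L^2$. So $f$ is invisible.

It remains to see that $f\ne0$. If $f=0$, then $u=0$. Its Cauchy data at $x=0$ give
\[
\int_{\gamma_v}\frac{\Xi(\lambda)}{\lambda-\mu}\,d\lambda=0\qquad(\im\mu<v).
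\]
By Cauchy's formula, $2\pi i\,\Xi(\mu)=\int_{\gamma_{b_2}}\Xi(\lambda)(\lambda-\mu)^{-1}d\lambda$ in the interior of $\mathcal O'$. With the third line of \eqref{Xi}, this bounds $\Xi$ where $\sigma\ge1$. With the second line, $\Xi$ is bounded on all of $\mathcal O'$. The maximum principle on $\mathcal O'\cap\{b>v\}$ then gives
\[
\log|\Xi|\le C-X(v)^{3/4}\big(1-2e^{v-b}\cos(a-3)\big),
\]
because $\cos(a-3)\ge1/2$. Taking $v=b-2$ yields $\log|\Xi|\le C-\frac12X(b-2)^{3/4}$. Since $\delta\to0$, \eqref{del} shows that $X(b)$ grows faster than every exponential of $b$. A bounded holomorphic function on a straight half-strip cannot decay at this rate unless it vanishes. So $\Xi\equiv0$, a contradiction.

Hence the space of invisible vectors is non-trivial, and therefore infinite-dimensional. This completes the proof of Theorem \ref{t2}.

\end{document}
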